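\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\vv}{\mathbf v}
\newcommand{\vw}{\mathbf w}
\newcommand{\vz}{\mathbf z}
\newcommand{\vy}{\mathbf y}
\newcommand{\vf}{\mathbf f}
\newcommand{\vF}{\mathbf F}
\newcommand{\vr}{\mathbf r}
\newcommand{\D}{\mathbf D}
\newcommand{\bS}{\mathbf S}
\newcommand{\thet}{\vartheta}
\newcommand{\thetah}{\hat\vartheta}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\lessapprox}
\newcommand{\ol}{\overline}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}
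\newcommand{\diver}{\operatorname{div}}

\begin{document}

\title[Global regularity with no-slip walls]{Global regularity for the
three-dimensional Navier--Stokes--Fourier system with no-slip walls and
prescribed wall temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an incompressible Newtonian heat-conducting fluid in a smooth bounded
three-dimensional container. The fluid adheres to the wall, which is kept at a
nonuniform temperature. Viscous heating, buoyancy and a smooth body force are
included. The heat conductivity is constant, and the viscosity increases with the
temperature like $\thet^\gamma$, where $1/3<\gamma\le1/2$.

We prove that for data of any size there is a unique global solution, smooth up to
the boundary for positive times. In particular, Rayleigh--B\'enard convection with
dissipative heating in such a fluid develops no singularity at any Rayleigh number.
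In the absence of forces the solution converges to the steady state uniformly and
exponentially fast.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded domain with $C^\infty$ boundary. The subject of
this paper is the system
\begin{align}
\partial_t\vv+(\vv\cdot\nabla)\vv-\diver\bS+\nabla p&=\thet\nabla\Phi+\vf,
 \qquad \diver\vv=0,\label{mom}\\
\partial_t\thet+\vv\cdot\nabla\thet-\kappa\Delta\thet
 &=\bS:\D\vv-\thet\,\vv\cdot\nabla\Phi\label{heat}
\end{align}
in $(0,\infty)\times\Omega$, with the initial and boundary conditions
\begin{equation}\label{bc}
(\vv,\thet)(0)=(\vv_0,\thet_0)\ \text{ in }\Omega,\qquad
(\vv,\thet)=(\mathbf 0,\thetah)\ \text{ on }(0,\infty)\times\partial\Omega .
\end{equation}
The unknowns are the velocity $\vv$, the pressure $p$ and the temperature $\thet$.
The stress is Newtonian, $\bS=\nu(\thet)\D\vv$, where $\D\vv$ is the symmetric part
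of $\nabla\vv$. We suppose that $\kappa>0$ is a constant and that
\begin{equation}\label{data}
\Phi\in C^\infty(\ol\Omega),\qquad \vf\in C^\infty([0,\infty)\times\ol\Omega),\qquad
0<\thetah\in C^\infty(\ol\Omega),\quad \Delta\thetah=0 .
\end{equation}
The viscosity $\nu$ is a smooth positive function on $(0,\infty)$ such that, for some
$\nu_0>0$ and $\gamma\in(1/3,1/2]$,
\begin{equation}\label{nu}
0\le s\nu'(s)\le\tfrac12\nu(s)\quad\text{for }s>0,\qquad
\nu(s)\ge\nu_0s^\gamma\quad\text{for }s\ge1 .
\end{equation}
Examples are $\nu(s)=a+bs^\gamma$ with $a\ge0$, $b>0$, and in particular the
square-root law of kinetic theory. The two terms containing $\Phi$ describe buoyancy
and adiabatic heating. If $\Phi$ and $\thetah$ are affine functions of $x_3$, we
obtain Rayleigh--B\'enard convection with dissipative heating, see \cite{KRT,ABL}.

Our starting point is the paper of Abbatiello, Bul\'\i\v cek and Kaplick\'y
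\cite{ABK}. It treats the boundary conditions \eqref{bc} with $\Phi=0$, $\vf=\mathbf0$
and power-law stresses whose coefficients are bounded in the temperature. The range of
exponents is supercritical and contains the Newtonian case. Since regularity,
uniqueness and the energy equality are unknown there, the authors introduce a special
class of weak solutions. They prove that such solutions exist and converge to the
steady state in an integral sense, and they leave buoyancy open. We show that for
Newtonian fluids obeying \eqref{nu} the underlying regularity problem has a positive
answer, with buoyancy included.

Weak solutions of three-dimensional incompressible Navier--Stokes--Fourier systems
were constructed in \cite{FM,BFM}, and for unbounded increasing viscosities in
\cite{BLM}. Large-data regularity was obtained for planar periodic flows in
\cite{BMS}. An $L^2$ maximal regularity result for the periodic system without
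convective terms, under a restriction on the dependence of $\nu$ on $\thet$, is
proved in \cite{BKM}. In three dimensions, global regular solutions were found at
small Mach number \cite{Gi} and at high initial temperature \cite{MS}. The idea that
viscous heating could prevent blow-up was pursued by Tarfulea \cite{Ta}. For periodic
models with viscosity and conductivity proportional to $\sqrt\thet$ he proved a
weighted enstrophy bound. It requires a small Prandtl number and, in the
incompressible case, an unproved Muckenhoupt condition on the temperature. We know of
no large-data regularity theorem for the three-dimensional boundary value problem.

The wall is a real obstacle. However hot the fluid becomes, the viscosity at the wall
remains $\nu(\thetah)$. Translations are not symmetries, and we have no useful
estimate of second normal derivatives until the very end of the proof. We work instead
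with tangential derivatives and with differences in time, and we combine three facts.
\begin{enumerate}
\item In the variables $(\vv,\sqrt\thet)$ the viscous and conductive terms form a
monotone operator. This is where the first condition in \eqref{nu} is used.
\item If the convective terms are regarded as given $L^2$ forces, monotonicity yields
almost one third of a time derivative of the \emph{full} gradient of
$(\vv,\sqrt\thet)$, up to the wall (Lemma~\ref{lem:time}).
\item Strain produces heat, and the total heat is bounded. A Korn inequality weighted
by the mean kinetic energy turns this into a subcritical bound for time averages of
$|\vv|^2$ (Lemma~\ref{lem:avg}). This is where $\gamma>1/3$ is used.
\end{enumerate}
A dyadic decomposition in time then shows that the convective terms are bounded by a
power less than one of themselves.

Several ingredients have well-known relatives. The conductive part of (1) is the
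decay of Hellinger distance and Fisher information along the heat flow. Functionals of
Fisher type were applied to heat-conducting fluids in \cite{Gi}. Bounding the time
derivative and then reading the system as an elliptic one goes back to \cite{NS}.
Fractional time differences were used for power-law fluids in \cite{BKP}. The dyadic
argument is in the spirit of the Fefferman--Phong inequality \cite{Fe}.

\subsection{Functional setting}
We write $\nm\cdot_q$ and $\nm\cdot_{k,q}$ for the norms of $L^q(\Omega)$ and
$W^{k,q}(\Omega)$. The symbol $\int$ without limits is the integral over $\Omega$, and
$\iint$ is the integral over space and the time interval in use. Let $L^2_{0,\diver}$
be the closure in $L^2$ of the solenoidal test functions, and put
\[
\cX_0=L^2_{0,\diver}\times L^2(\Omega),\qquad
\cX_1=\cX_0\cap W^{2,2}(\Omega;\R^4)\cap W^{1,2}_0(\Omega;\R^4).
\]
We often use Korn's identity $\nm{\nabla\vy}_2^2=2\nm{\D\vy}_2^2$ for solenoidal
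$\vy$ with zero trace. For a vector field $X$ we set $Xg=(X\cdot\nabla)g$.

For a function $a$ on $(0,T)\times\Omega$ let $\delta_ha(t)=a(t+h)-a(t)$, and let
$\nm{\delta_ha}_{L^2}$ be its norm in $L^2((0,T-h)\times\Omega)$. For $0<s<1$ the norm
of $H^s=H^s(0,T;L^2(\Omega))$ is given by
\[
\nm a_{H^s}^2=\nm a_{L^2}^2+\int_0^Th^{-1-2s}\nm{\delta_ha}_{L^2}^2\,{\rm d}h .
\]

\subsection{The notion of solution}
\begin{definition}
A pair $(\vv,\thet)$ is a strong solution on $[0,T^*)$ if
\[
(\vv,\thet-\thetah)\in W^{1,10}(0,T;\cX_0)\cap L^{10}(0,T;\cX_1)
\quad\text{for every }T<T^*,
\]
$\thet>0$ on $[0,T^*)\times\ol\Omega$, and \eqref{mom}--\eqref{bc} hold almost
everywhere with some pressure.
\end{definition}
The exponent $10$ is chosen so that strong solutions are continuous in time with
values in $W^{1,4}(\Omega)$. It plays no other role.

\subsection{Main results}
\begin{theorem}\label{thm:reg}
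Assume \eqref{data} and \eqref{nu}. Let $(\vv_0,\thet_0-\thetah)\in\cX_1$ and
$\thet_0>0$ on $\ol\Omega$. Then \eqref{mom}--\eqref{bc} has exactly one strong
solution on $[0,\infty)$, and $\vv,\thet\in C^\infty((0,\infty)\times\ol\Omega)$.
\end{theorem}

\begin{theorem}\label{thm:stab}
Suppose in addition that $\Phi=0$ and $\vf=\mathbf 0$. Then there are $\mu>0$,
depending only on $\Omega$, $\kappa$ and $\nu(\min\thet_0)$, and $C>0$, depending on
the data, such that
\[
\nm{\vv(t)}_\infty+\nm{\thet(t)-\thetah}_\infty\le Ce^{-\mu t}
\qquad\text{for all }t\ge0 .
\]
\end{theorem}

No relation between $\kappa$ and $\nu$ and no smallness is required. If $\Phi=0$, the
theorems also cover Sutherland's law $\nu(s)=as^{3/2}/(s+s_0)$, provided
$\min\thet_0>2s_0$. Indeed, \eqref{nu} then holds after the shift
$\thet\mapsto\thet-2s_0$.

Some growth of $\nu$ is necessary. For constant $\nu$ and $\Phi=0$, equation
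\eqref{mom} is the Navier--Stokes system. The forced blow-up solution of \cite{OA}, in
the compactly supported form of \cite[Corollary~1.3]{LR}, can be rescaled to fit into
$\Omega$, so Theorem~\ref{thm:reg} fails. We do not claim that the range of $\gamma$ is
optimal. We also do not treat variable conductivity, non-Newtonian stresses or the
bounded viscosities of \cite{ABK}.

Theorem~\ref{thm:reg} is proved in Section~\ref{sec:reg} and Theorem~\ref{thm:stab} in
Section~\ref{sec:stab}. The local theory and an embedding lemma are in the Appendix.

\section{Global regularity -- the proof of Theorem~\ref{thm:reg}}\label{sec:reg}

\subsection{The quantities to be estimated}
By Lemma~\ref{lem:local} there is a unique maximal strong solution on some interval
$[0,T^*)$. After moving the origin of time slightly forward, we may assume that it is
smooth on $[0,T^*)\times\ol\Omega$. Fix $T_1\in(0,T^*)$ and $T_0\ge T_1$. We work on
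$[0,T]$, where $T_1\le T\le T_0$ and $T<T^*$. The constants $c,C>0$ may depend on the
data, on $T_0$ and on the solution on $[0,T_1]$, but not on $T$.

We use the abbreviations
\[
u=\sqrt\thet,\quad U=(\vv,u),\quad \eta=\ln\thet,\quad \hat\eta=\ln\thetah,\quad
\D=\D\vv,\quad \nu=\nu(\thet),\quad Q=\nu|\D|^2,\quad P=\partial_t-\kappa\Delta .
\]
All convective and forcing terms are collected in
\[
\vF=\vf+\thet\nabla\Phi-(\vv\cdot\nabla)\vv,\qquad
G=-\vv\cdot\nabla u-\tfrac12u\,\vv\cdot\nabla\Phi .
\]
The equations become
\begin{equation}\label{sys}
\partial_t\vv-\diver\bS+\nabla p=\vF,\qquad P\thet=Q+2uG,\qquad
Pu=\kappa\frac{|\nabla u|^2}{u}+\frac Q{2u}+G .
\end{equation}
The two numbers that govern the proof are
\[
\Gamma=2+\frac1T+\iint(|\vF|^2+G^2),\qquad M=2+\sup_{[0,T]}\nm{\partial_tU}_2 .
\]
We write $A\la A'$ if for every $\eps>0$ there is a constant $C_\eps$ such that
$A\le C_\eps M^\eps A'$. We shall prove first that $\Gamma\la1$ and then that $M\la1$.
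The latter means that $M\le C$.

\subsection{Energy and entropy estimates}
The function $\tilde\thet=\thet e^\Phi$ satisfies
\[
P\tilde\thet+(\vv+2\kappa\nabla\Phi)\cdot\nabla\tilde\thet
-\kappa(|\nabla\Phi|^2-\Delta\Phi)\tilde\thet=e^\Phi Q\ge0 .
\]
The minimum principle and \eqref{nu} give
\begin{equation}\label{low}
\thet\ge\underline\thet\ge c,\qquad c\,\thet^\gamma\le\nu\le Cu .
\end{equation}
If $\Phi=0$, one can take $\underline\thet=\min\thet_0$.

Test \eqref{mom} with $\vv$ and \eqref{heat} with $1-\thetah/\thet$, and add. Since
$\thetah|\nabla\eta|^2-\nabla\eta\cdot\nabla\thetah\ge-C$, the quantity
$\mathcal E=C+\int(\frac12|\vv|^2+\thet-\thetah\eta)\ge1+\frac12\nm U_2^2$ satisfies
\[
\mathcal E'\le C+C\nm\vv_2(1+\nm\eta_2)\le C\mathcal E^{3/4}.
\]
Here we used $\eta^2\le Cu$. Hence
\begin{equation}\label{energy}
\sup_{[0,T]}\nm U_2\le C .
\end{equation}
No Gronwall argument is used below. Consequently, \emph{if $\Phi=0$ and
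$\vf=\mathbf0$, all constants $C$, $C_\eps$ and $1/c$ are bounded by polynomials in
$T_0$.} This will be needed in Section~\ref{sec:stab}.

Define
\[
B(t)=1+\nm Q_1^{1/2}+\nm{\nabla u}_2,\qquad L(t)=\ln(2+\nm\thet_\infty).
\]
Then $\nm U_{1,2}\le CB$ and $\int\thet|\vv|\le\nm u_{12/5}^2\nm\vv_6\le CB^{3/2}$.
Testing \eqref{mom} with $\vv$ and \eqref{heat} with $\eta-\hat\eta$, we obtain
\begin{align*}
\tfrac12\ddt\nm\vv_2^2+\nm Q_1&\le CB^{3/2},\\
\ddt\int\thet(\eta-\hat\eta-1)+4\kappa\nm{\nabla u}_2^2&\le CL(\nm Q_1+B^{3/2}).
\end{align*}
The two time derivatives are bounded in modulus by $CM$ and $CLM$. We may also
integrate them in time, using $\thet(\eta-\hat\eta-1)\ge-\thetah$. With Young's
inequality these two readings give
\begin{equation}\label{B}
B^2\le CL^4M\quad\text{on }[0,T],\qquad \int_0^TB^2\le C\sup_{[0,T]}L^4 .
\end{equation}
Finally, \eqref{low} and \eqref{energy} imply
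\begin{equation}\label{FG}
\nm\vF_2+\nm G_2\le C\big(\nm u_\infty+\big\||\vv||\nabla U|\big\|_2\big)
\le C\nm U_\infty B,\qquad \nm\bS_2^2\le C\nm u_\infty B^2 .
\end{equation}

\subsection{Tangential derivatives}
Let $X_1,\dots,X_6$ be the solenoidal fields tangent to $\partial\Omega$ given by
Lemma~\ref{lem:emb}. For each of them $\int Xg=0$ for all smooth $g$. The operator
\[
\cL\vy=X\vy-(\vy\cdot\nabla)X
\]
preserves the class of smooth solenoidal fields vanishing on $\partial\Omega$. We drop
the index of $X$ and put $\vz=\cL\vv$ and $k=X\eta$. Define $N(t)>0$ by
\[
N^2=B^2+\sum\Big(\nm{\nabla\vz}_2^2+\int\thet|\nabla k|^2\Big),
\]
where the sum runs over the six fields.

As in \cite{LV}, the identity $\int\thet k^4=\int k^3X\thet=-3\int\thet k^2Xk$ gives
\begin{equation}\label{LV}
\nm{uk^2}_2\le CN .
\end{equation}
Since $4(Xu)^2=\thet k^2$, it follows that
\[
\nm{\nabla (Xu)^2}_1\le\nm{\nabla u}_2\nm{uk^2}_2+\nm{uk}_2\nm{u\nabla k}_2\le CBN .
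\]
Also $\nm{X\vv}_{1,2}+\nm k_{1,2}\le CN$ and $\nm{|X\vv|^2}_{1,1}\le CBN$. The first
part of Lemma~\ref{lem:emb} now gives
\begin{equation}\label{holder}
\nm\vv_{C^{1/6}}+\nm\eta_{C^{1/6}}\le CN ,
\end{equation}
and so $\nm U_{C^{1/6}}\le CN\nm U_\infty$. The second part then gives, for every
$\eps>0$,
\begin{equation}\label{agmon}
\nm U_\infty\le C_\eps B^{1/2}N^{1/2+\eps}.
\end{equation}

\begin{lemma}\label{lem:tan}
Put $\hat k=X\hat\eta$, $\hat\psi=X\hat k+\frac12\hat k^2$ and
$\psi=\hat\psi-Xk-\frac12k^2$. At every time,
\begin{equation}\label{tan}
cN^2\le\sum\int\big(\partial_t\vv\cdot\cL\vz-\tfrac14\psi\,\partial_t\thet\big)
+C\big(\nm\vF_2^2+\nm G_2^2+\nm u_\infty B^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta=\thet\nu'(\thet)/\nu(\thet)\in[0,\frac12]$. We have
$\D\cL\vy=X\D\vy+R\vy$, where $R$ is a first order linear operator with smooth
coefficients. Integrating by parts along $X$ twice,
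\[
-\int\bS:\D\cL\vz=\int X\bS:X\D-\int\bS:(XR\vv+R\vz).
\]
Here $\nm{XR\vv}_2+\nm{R\vz}_2\le CN$ and $X\bS=\nu(X\D+\beta k\D)$. Testing the
momentum equation with $-\cL\vz$ therefore gives
\begin{equation}\label{t1}
-\int\partial_t\vv\cdot\cL\vz+\int\nu\big(|X\D|^2+\beta k\D:X\D\big)
\le C(\nm\bS_2+\nm\vF_2)N .
\end{equation}

The function $\psi$ vanishes on $\partial\Omega$, because $X$ is tangential. By
\eqref{LV}, $\nm{u\psi}_2\le CN$. Commuting $X$ with $\nabla$ produces errors bounded
by $C\int|\nabla\thet||\nabla k|\le CBN$. Hence
\[
\int\nabla\thet\cdot\nabla\psi
=\int\big(\nabla(\thet k)-k\nabla\thet\big)\cdot\nabla k+O(BN)
=\int\thet|\nabla k|^2+O(BN).
\]
Moreover $\int Q\psi=\int(kXQ-\frac12k^2Q)+O(B^2)$ and $XQ=\beta kQ+2\nu\D:X\D$.
Testing the equation for $\thet$ in \eqref{sys} with $\psi$ gives
\begin{equation}\label{t2}
\int\psi\,\partial_t\thet+\kappa\int\thet|\nabla k|^2
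+\int\nu\big((\tfrac12-\beta)k^2|\D|^2-2k\D:X\D\big)\le C(B+\nm G_2)N .
\end{equation}

Add one quarter of \eqref{t2} to \eqref{t1}. The terms containing $\nu$ combine into
\[
\nu\Big[(\tfrac12+\beta)|X\D|^2+(\tfrac12-\beta)\big|X\D-\tfrac12k\D\big|^2\Big]
\ge\tfrac12\nu|X\D|^2 .
\]
By Korn's identity, $\nm{\nabla\vz}_2\le C(\nm{X\D}_2+B)$. Summation over the fields,
\eqref{FG} and Young's inequality give \eqref{tan}.
\end{proof}

We first use \eqref{tan} at a fixed time. The terms with time derivatives are at most
$CMN$. By \eqref{agmon} and $B\le N$ we have $L\le C\ln(2+N)$, so \eqref{B} gives
$B^3\le CM^{3/2}N^{1/8}$. Using \eqref{FG} and \eqref{agmon} with $\eps=1/16$, we get
\[
N^2\le C(M^2+B^3N^{9/8})\le C(M^2+M^{3/2}N^{5/4}).
\]
Thus $N\le CM^2$. Together with \eqref{B}, \eqref{FG} and \eqref{agmon} this yields
\begin{equation}\label{poly}
\begin{gathered}
N\le CM^2,\qquad \nm U_\infty\le CM^3,\qquad \Gamma\le CM^{10},\\
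B^2\la M,\qquad \int_0^TB^2\la1,\qquad \nm U_\infty\la(BN)^{1/2}.
\end{gathered}
\end{equation}
In particular, logarithms and arbitrarily small powers of $\nm U_\infty$, $N$ and
$\Gamma$ can be absorbed in the symbol $\la$.

\subsection{Differences in time}
Put $\cG=(\sqrt\nu\,\D,\nabla\vv,\nabla u)$, so that $B$ is comparable to
$1+\nm\cG_2$.

\begin{lemma}\label{lem:time}
For every $\sigma\in(0,1/3)$, uniformly in $0<h\le1/\Gamma$,
\[
\sup_t\nm{\delta_hU(t)}_2+\nm{\delta_h\cG}_{L^2}\la(\Gamma h)^\sigma,\qquad
\nm{\delta_hU}_{L^2}\la(\Gamma h)^{2\sigma}.
\]
\end{lemma}

\begin{proof}
The indices $1$ and $2$ denote values at the times $t$ and $t+h$, where
$t\in(0,T-h)$. We write $\delta=\delta_h$ and set
\begin{gather*}
\Theta=\thet_1+\thet_2,\qquad Q_*=Q_1+Q_2,\qquad G_*=|G_1|+|G_2|,\qquad
J=(\delta u)^2,\qquad j=J/\Theta\le1,\\
V(h)=\nm{\delta_hU}_{L^2}^2,\qquad y(h)=\sup_{h'\le h}\big(\Gamma V(h')\big)^{1/2},
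\qquad \omega^2=h^2+y .
\end{gather*}

\emph{Step 1: monotonicity.} Define
\[
\cM=2\,\delta\bS:\delta\D-\delta u\,\delta(Q/u),\qquad
K=u_1u_2\,|\nabla\ln(u_2/u_1)|^2 .
\]
One checks that $|\nabla\delta u|^2-\delta u\,\delta(|\nabla u|^2/u)=K$. Hence the
last equation in \eqref{sys} gives
\begin{equation}\label{PJ}
PJ=2\,\delta\bS:\delta\D-\cM-2\kappa K+2\,\delta u\,\delta G .
\end{equation}
Both $J$ and $\nabla J$ vanish on $\partial\Omega$. We integrate \eqref{PJ} and add
the difference of the momentum equations tested with $2\delta\vv$. This gives
\begin{equation}\label{contr}
\ddt\nm{\delta U}_2^2+\int(\cM+2\kappa K)
=2\int(\delta\vF\cdot\delta\vv+\delta G\,\delta u).
\end{equation}

To estimate $\cM$ at a point we may assume, by symmetry, that $u_2\ge u_1$. Put
$\xi=u_2/u_1$ and $\rho=\nu_2/\nu_1$. By \eqref{nu}, $1\le\rho\le\xi$. Expanding,
\[
\cM=\nu_2|\delta\D|^2
+\nu_1\Big[(1+\xi-\rho)|\D_1|^2-2\D_1:\D_2+\frac\rho\xi|\D_2|^2\Big].
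\]
The bracket is nonnegative, since $(1+\xi-\rho)\rho-\xi=(\rho-1)(\xi-\rho)\ge0$.
Furthermore, $\delta\bS=\nu_1\delta\D+(\nu_2-\nu_1)\D_2$ and
$1-1/\rho\le\delta u/u_2\le\sqrt{2j}$. The same decomposition applies to
$\sqrt\nu\,\D$. Therefore
\begin{equation}\label{alg}
\begin{gathered}
\cM\ge\max(\nu_1,\nu_2)|\delta\D|^2,\qquad
|\delta\bS:\delta\D|\le\cM+\sqrt{2jQ_*\cM},\\
|\delta(\sqrt\nu\,\D)|^2\le C(\cM+jQ_*).
\end{gathered}
\end{equation}
Smoothness on $[0,T_1]$ and \eqref{energy} give $\nm{\delta U(0)}_2\le Ch$. Integrating
\eqref{contr} and using the Cauchy--Schwarz inequality, we conclude that
\begin{equation}\label{s1}
\sup_t\nm{\delta U}_2^2+\iint\big(\cM+K+|\delta u|G_*\big)\le C\omega^2 .
\end{equation}

\emph{Step 2: the full gradient of $\delta u$.} The term $K$ does not control
$\nabla\delta u$. To see what is missing, write
$(u_1,u_2)=\sqrt\Theta\,(\cos\alpha,\sin\alpha)$, and put $\zeta=\nabla\ln\Theta$ and
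\[
\vr=\nabla\delta u-\tfrac12\delta u\,\zeta
=\sqrt\Theta\,(\cos\alpha+\sin\alpha)\nabla\alpha .
\]
Then
\begin{equation}\label{polar}
|\vr|^2\le2\Theta|\nabla\alpha|^2\le K,\qquad
|\nabla u_1|^2+|\nabla u_2|^2=\tfrac14\Theta|\zeta|^2+\Theta|\nabla\alpha|^2 .
\end{equation}
So we need a bound for $J|\zeta|^2$.

Let $\eps\in(0,1/2)$, $a\in\{0,\eps\}$ and $\Xi=J^{1+\eps}\Theta^{-\eps-a}$. This is a
$C^2$ function, $0\le\Xi\le CJ$, and $\nabla\Xi=0$ on $\partial\Omega$. The chain rule
gives
\begin{equation}\label{PXi}
\begin{split}
P\Xi=\Theta^{-a}j^\eps\Big\{&(1+\eps)PJ-(\eps+a)\,j\,P\Theta\\
&-4\kappa(1+\eps)\big(\eps|\vr|^2-a\,\delta u\,\vr\cdot\zeta\big)
+\kappa a(1-a)J|\zeta|^2\Big\}.
\end{split}
\end{equation}
By \eqref{sys}, \eqref{PJ} and \eqref{alg},
\[
|PJ|\le C\big(\cM+K+\sqrt{jQ_*\cM}+|\delta u|G_*\big),\qquad
|jP\Theta-jQ_*|\le2|\delta u|G_* .
\]
Also $|\iint P\Xi|\le C\omega^2$ by \eqref{s1}. We integrate \eqref{PXi} twice. For
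$a=0$ we solve for the term $\eps j^{1+\eps}Q_*$. For $a=\eps$ we solve for the last
term, using the bound just obtained. In both cases Young's inequality, \eqref{s1} and
\eqref{polar} handle the remaining terms. The result is
\[
\iint j^{1+\eps}Q_*+\iint\Theta^{-\eps}j^\eps J|\zeta|^2\le C_\eps\omega^2 .
\]
On the set $\{j>h^2\}$ we have $j^{-\eps}\Theta^\eps\le C(M^6/h^2)^\eps$. On its
complement we use $h^2\int_0^TB^2\la\omega^2$. In view of \eqref{alg}, \eqref{polar}
and Korn's identity, we arrive at
\begin{equation}\label{s2}
\iint j\big(Q_*+|\nabla u_1|^2+|\nabla u_2|^2\big)+\nm{\delta\cG}_{L^2}^2\le A\omega^2 .
\end{equation}
Here and below $A=C_\eps(M/h)^\eps\ge1$, with $\eps>0$ arbitrarily small.

\emph{Step 3: the size of $\omega$.} Differentiation with respect to $h$ gives
$V'(h)\le2\iint\partial_tU_2\cdot\delta U$. By \eqref{sys},
\begin{align*}
\int\partial_tU_2\cdot\delta U
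={}&-\int\big(\bS_2:\delta\D+\kappa\nabla u_2\cdot\nabla\delta u\big)
+\int\Big(\kappa|\nabla u_2|^2+\frac{Q_2}2\Big)\frac{\delta u}{u_2}\\
&+\int(\vF_2\cdot\delta\vv+G_2\,\delta u).
\end{align*}
We have $|\bS_2:\delta\D|\le\sqrt{Q_2\cM}$ and $\delta u/u_2\le\sqrt{2j}$. The
Cauchy--Schwarz inequality, \eqref{s1}, \eqref{s2} and $\int_0^TB^2\la1$ therefore
give $V'(h)\le A(\omega+y)$. The functions $\omega$ and $y$ are nondecreasing. With
$x=\Gamma h\in[h,1]$, integration in $h$ yields
\[
y^2\le CAx\,(x+y^{1/2}+y).
\]
Hence $\omega^2\le CAx^{2/3}$ and $V^{1/2}\le y\le CAx^{2/3}$. Finally,
$A=C_\eps(M\Gamma)^\eps x^{-\eps}$ and $\Gamma\le CM^{10}$. The lemma follows from
\eqref{s1} and \eqref{s2}.
\end{proof}

For $h>1/\Gamma$ we use the trivial bounds $\nm{\delta_h\cG}_{L^2}\la1$ and
$\nm{\delta_hU}_{L^2}\le C$. Together with the lemma and the embedding
$H^{1/4}(0,T)\subset L^4(0,T)$, they give
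\begin{equation}\label{Hs}
\nm\cG_{H^s}\la\Gamma^s,\quad \nm U_{H^{2s}}\la\Gamma^{2s}\quad(0<s<\tfrac13),\qquad
\nm B_{L^4(0,T)}\la\Gamma^{1/4}.
\end{equation}
We can now integrate Lemma~\ref{lem:tan} in time.

\begin{lemma}\label{lem:sup}
$\nm U_{L^{8/3}(0,T;L^\infty(\Omega))}\la\Gamma^{3/8}$.
\end{lemma}

\begin{proof}
Since $Xk+\frac12k^2=2X(Xu)/u$, integration by parts along $X$ gives
\[
\int\big(\partial_t\vv\cdot\cL\vz-\tfrac14\psi\,\partial_t\thet\big)
=-\tfrac12\ddt\int\big(|\vz|^2+(Xu)^2+\tfrac12\thet\hat\psi\big)
-2\int\partial_t\vv\cdot(\D X)\vz .
\]
The time integral of the first term on the right is at most $C$.

For the second term let $s\in(0,1/3)$. Extension by zero is bounded on $H^s$, so
Plancherel's theorem gives
\[
\Big|\iint\partial_t\vv\cdot(\D X)\vz\Big|
\le C\nm\vv_{H^{1-s}}\nm{\nabla\vv}_{H^s}
\le C\nm\vv_{H^{2s}}^{1-\iota}M^\iota\nm{\nabla\vv}_{H^s},
\qquad \iota=\frac{1-3s}{1-2s}.
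\]
We have interpolated between $H^{2s}$ and $H^1$. As $\iota\to0$ for $s\to1/3$,
\eqref{Hs} shows that this term is $\la\Gamma$.

By \eqref{tan}, \eqref{poly}, H\"older's inequality and \eqref{Hs},
\[
\nm N_{L^2(0,T)}^2\la\Gamma+\int_0^TN^{1/2}B^{5/2}
\la\Gamma+\nm N_{L^2(0,T)}^{1/2}\,\Gamma^{5/8}.
\]
Thus $\nm N_{L^2(0,T)}^2\la\Gamma$. Using \eqref{poly} once more,
$\nm U_{L^{8/3}(0,T;L^\infty)}\la\nm B_{L^4(0,T)}^{1/2}\nm N_{L^2(0,T)}^{1/2}
\la\Gamma^{3/8}$.
\end{proof}

\subsection{Time averages of the kinetic energy}
Put $m=2-2\gamma\in[1,4/3)$. In this subsection $I=[t_0,t_0+\tau]\subset[0,T]$ is an
interval with $\tau\le1/\Gamma$. A bar denotes the mean value over $I$, and
$e=\ol{|\vv|^2}$.

\begin{lemma}\label{lem:avg}
There is $b\in(0,1)$, depending only on $\gamma$, with the following property. For
each $I$ there is $\lambda_I>0$ such that
\begin{equation}\label{avg}
\int(e-\lambda_I)_+\big(\ol{|\nabla U|}\big)^2
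\le C\;\ol{\nm u_\infty^{2-m}}\;\Big(\ol{\nm u_\infty^{m-1}B}\Big)^2,
\end{equation}
and $\lambda_I\la\Gamma^b(\Gamma\tau)^{-b(1-\sigma)}$ for every $\sigma\in(0,1/3)$,
uniformly in $I$.
\end{lemma}

\begin{proof}
\emph{Step 1: the heat equation bounds the strain.} Let $g=u^m=\thet^{1-\gamma}$. By
\eqref{sys} and \eqref{low},
\[
Pg=(1-\gamma)\thet^{-\gamma}Q+4\kappa\gamma(1-\gamma)u^{m-2}|\nabla u|^2+mu^{m-1}G
\ge c\big(|\D|^2+u^{m-2}|\nabla u|^2\big)-mu^{m-1}|G| .
\]
Averaging over $I$, we obtain
\begin{equation}\label{strain}
c\,\big(\ol{|\D|^2}+\ol{u^{m-2}|\nabla u|^2}\big)\le H-\kappa\Delta\ol g,\qquad
H=\frac{|\delta_\tau g(t_0)|}\tau+m\,\ol{u^{m-1}|G|}.
\end{equation}
H\"older's inequality, \eqref{energy} and Lemma~\ref{lem:time} give
\begin{equation}\label{H}
1+\nm H_{2/m}\le1+\frac C\tau\big(\nm{\delta_\tau u(t_0)}_2+(\Gamma\tau)^{1/2}\big)
\la\frac{(\Gamma\tau)^\sigma}{\tau}.
\end{equation}
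Since $m<4/3$, we can fix $d\in(0,1/2)$ such that
\[
\frac1b:=\frac53(1-d)-\frac m2>1 .
\]
Put $\lambda=\lambda_I=(1+\nm H_{2/m})^b$. The asserted bound for $\lambda_I$ follows
from \eqref{H}.

\emph{Step 2: a weighted Korn inequality.} Fix $n\ge1/(bd)$ and define
\[
\varphi(s)=s\min(1,s/\lambda)^n,\qquad \chi=\varphi(e).
\]
Then $\chi$ is Lipschitz continuous, $\chi=0$ on $\partial\Omega$, and
$\chi\ge(e-\lambda)_+$. Moreover $\varphi\le s\varphi'\le(n+1)\varphi$ and
$\varphi'\le n+1$. Consequently,
\begin{equation}\label{chain}
|\nabla\chi|^2+|\nabla\sqrt{e\chi}|^2\le C\varphi'(e)|\nabla e|^2 .
\end{equation}
For solenoidal $\vv$ we have the identities
\[
|\nabla\vv|^2=2|\D|^2-\diver\big((\vv\cdot\nabla)\vv\big),\qquad
(\vv\cdot\nabla)\vv=2(\D\vv)\vv-\tfrac12\nabla|\vv|^2 .
\]
We average them over $I$, multiply by $\chi$ and integrate. This gives
\[
\int\chi\,\ol{|\nabla\vv|^2}+\frac12\int\varphi'(e)|\nabla e|^2
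=2\int\chi\,\ol{|\D|^2}+2\int\varphi'(e)\nabla e\cdot\ol{(\D\vv)\vv}.
\]
The sign of the second term on the left is the key point. Since
$|\ol{(\D\vv)\vv}|^2\le e\,\ol{|\D|^2}$ and $e\varphi'(e)\le(n+1)\chi$, Young's
inequality yields
\begin{equation}\label{korn}
\int\chi\,\ol{|\nabla\vv|^2}+\int\varphi'(e)|\nabla e|^2\le C\int\chi\,\ol{|\D|^2}.
\end{equation}

\emph{Step 3: absorbing the source.} Let $r=2/(2-m)\in[2,3)$ be the exponent conjugate
to $2/m$. We test \eqref{strain} with $\chi$, and use \eqref{korn}, \eqref{chain} and
the Sobolev inequality for $\sqrt{e\chi}$. We obtain
\begin{equation}\label{cacc}
\nm{e\chi}_3+\int\chi\,\big(\ol{|\nabla\vv|^2}+\ol{u^{m-2}|\nabla u|^2}\big)
\le C\nm H_{2/m}\nm\chi_r+C\nm{\nabla\ol g}_2^2 .
\end{equation}
Put $a=1-r(1-d)/3\in(0,1)$, so that $r/b=r(1-2d)+a$. We claim that
\[
\chi^r\le\lambda^{-r/b}(e\chi)^{r(1-d)}e^a .
\]
Indeed, with $e=\lambda s$ this reads $\min(1,s)^{nrd}\le s^{r/b}$, which holds because
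$nd\ge1/b$. Since $\nm e_1\le C$, H\"older's inequality gives
\[
\nm\chi_r\le C\lambda^{-1/b}\nm{e\chi}_3^{1-d}.
\]
By the choice of $\lambda$, the first term on the right of \eqref{cacc} is at most
$C\nm{e\chi}_3^{1-d}$. It can be absorbed, so the left side of \eqref{cacc} is bounded
by
\[
C(1+\nm{\nabla\ol g}_2^2)\le C\Big(\ol{\nm u_\infty^{m-1}B}\Big)^2 .
\]
Finally, the Cauchy--Schwarz inequality in time and $u\ge c$ give
\[
\big(\ol{|\nabla U|}\big)^2\le C\;\ol{\nm u_\infty^{2-m}}\,
\big(\ol{|\nabla\vv|^2}+\ol{u^{m-2}|\nabla u|^2}\big).
\]
This proves \eqref{avg}.
\end{proof}

\subsection{The estimate of the convective terms}
\begin{lemma}\label{lem:Gamma}
$\Gamma\la1$.
\end{lemma}

\begin{proof}
Fix $\sigma=b/(2+b)<1/3$, so that $2\sigma=b(1-\sigma)$. Divide $[0,T]$ into $2^l$
intervals of length $\tau_l=2^{-l}T$. Let $E_l$ be the operator that replaces a
function by its mean value in time on each of them. Choose $l_0$ with
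$1/(2\Gamma)<\tau_{l_0}\le1/\Gamma$, and put $l_1=l_0+\lceil4\sigma^{-1}\log_2M\rceil$.
By Lemma~\ref{lem:time}, for $l\ge l_0$,
\begin{equation}\label{haar}
\nm{\nabla U-E_l\nabla U}_{L^2}^2
\le\frac1{\tau_l}\int_0^{\tau_l}\nm{\delta_h\nabla U}_{L^2}^2\,{\rm d}h
\la(\Gamma\tau_l)^{2\sigma}.
\end{equation}
We decompose
\[
\nabla U=E_{l_0}\nabla U+\sum_{l=l_0}^{l_1-1}(E_{l+1}-E_l)\nabla U
+(\nabla U-E_{l_1}\nabla U).
\]
By \eqref{poly} and \eqref{haar}, the last term satisfies
$\iint|\vv|^2|\nabla U-E_{l_1}\nabla U|^2\la M^6M^{-8}\le1$.

Let $W$ be any of the other terms, and let $l$ be its index, with $l=l_0$ for the
first one. Then $\nm W_{L^2}^2\la(\Gamma\tau_l)^{2\sigma}$. For the first term this
follows from $\int_0^TB^2\la1$, and for the others from \eqref{haar}. On each interval
$I$ of generation $l$, the function $|W|$ is independent of time and
$|W|\le\ol{|\nabla U|}$. Therefore
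\[
\int_I\int|\vv|^2|W|^2=\tau_l\int e|W|^2
\le\lambda_I\int_I\int|W|^2+\tau_l\int(e-\lambda_I)_+\big(\ol{|\nabla U|}\big)^2 .
\]
We sum over $I$ and apply Lemma~\ref{lem:avg}. By the choice of $\sigma$, the first
terms add up to $\la\Gamma^b$. The second terms add up to at most
\[
C\int_0^TE_l\big(\nm u_\infty^{2-m}\big)\Big(E_l\big(\nm u_\infty^{m-1}B\big)\Big)^2
\le C\nm u_{L^{8/3}(0,T;L^\infty)}^m\nm B_{L^4(0,T)}^2\la\Gamma^{3m/8+1/2}.
\]
Here we used that $E_l$ is a contraction on every $L^q(0,T)$, and H\"older's
inequality with
\[
\tfrac38(2-m)+2\big(\tfrac38(m-1)+\tfrac14\big)=\tfrac{3m}8+\tfrac12<1 .
\]
The last bound then comes from Lemma~\ref{lem:sup} and \eqref{Hs}.

The decomposition has $O(\ln M)$ terms. Hence
$\iint|\vv|^2|\nabla U|^2\la\Gamma^{b_0}$, where $b_0=\max(b,3m/8+1/2)\in[7/8,1)$.
Also $\int_0^T\nm u_\infty^2\la\Gamma^{3/4}$ by Lemma~\ref{lem:sup}. Now \eqref{FG}
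gives $\Gamma\la\Gamma^{b_0}$, and the lemma follows.
\end{proof}

\subsection{The time derivative}
We now prove that $M\le C$. In this subsection $\vw=\partial_t\vv$,
$\phi=\partial_tu$ and $k=\partial_t\eta=2\phi/u$. Put
\[
Y=\nm{\partial_tU}_2^2,\qquad \cD=\int\big(\nu|\D\vw|^2+\thet|\nabla k|^2\big),\qquad
Z=1+\sup_{[0,T]}Y+\int_0^T\cD .
\]
Then $M\le3Z^{1/2}$. We divide \eqref{contr} by $h^2$, use \eqref{alg} and let $h\to0$.
This gives
\[
Y'+c\cD\le2\int(\partial_t\vF\cdot\vw+\phi\,\partial_tG).
\]
After integration by parts, the convective contributions to the last integral are
\[
\int\vv\cdot(\vw\cdot\nabla)\vw+\frac14\int\thet\,\vw\cdot\nabla k
\le C\nm U_\infty Y^{1/2}\cD^{1/2}.
\]
The contributions of $\vf$ and $\Phi$ are at most $C\nm U_\infty(1+Y)$. Hence
\[
Z\le C+C\int_0^T\nm U_\infty^2(1+Y).
\]
By Lemmas~\ref{lem:sup} and~\ref{lem:Gamma}, $\int_0^T\nm U_\infty^{8/3}\la1$. The
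times at which $\nm U_\infty^2>\Lambda$ contribute at most
$CZ\Lambda^{-1/3}\int_0^T\nm U_\infty^{8/3}$ to the right side. This is at most $Z/2$
for a suitable $\Lambda\la1$. Therefore
\begin{equation}\label{Z}
Z\la1+\int_0^TY .
\end{equation}

To estimate the last integral we test the first two equations in \eqref{sys} with
$\vw$ and $k$, which vanish on $\partial\Omega$. We get
\[
\nm\vw_2^2=\int(\vF\cdot\vw-\bS:\D\vw),\qquad
4\nm\phi_2^2=\int(4G\phi-\kappa\nabla\thet\cdot\nabla k+Qk).
\]
The terms with $\bS$ and $\nabla\thet$ are bounded by $CB\cD^{1/2}$. For the last term
let $\Pi=\int_{\underline\thet}^{\thet}\nu(s)s^{-1}\,{\rm d}s$. Then $0\le\Pi\la\nu$
and $Qk=|\D|^2\partial_t\Pi$. By \eqref{poly},
\[
\iint Qk\le\int(\Pi|\D|^2)(T)-2\iint\Pi\,\D:\D\vw\la M+Z^{1/2}.
\]
Altogether $\int_0^TY\la\Gamma+Z^{1/2}\la Z^{1/2}$. By \eqref{Z}, $Z\la1$, and so
$M\la1$. Thus $M\le C$, and \eqref{poly} and \eqref{holder} give
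\begin{equation}\label{final}
\sup_{[0,T]}\big(\nm{\partial_tU}_2+\nm U_{1,2}+\nm\vv_{C^{1/6}}
+\nm\thet_{C^{1/6}}\big)\le C .
\end{equation}

\subsection{Conclusion}
Suppose that $T^*<\infty$ and take $T_0=T^*$. By \eqref{final} and \eqref{FG}, the
functions $\vF-\partial_t\vv$ and $uG-u\partial_tu$ are bounded in $L^2(\Omega)$ on
$[0,T^*)$. The viscosity is bounded below and uniformly H\"older continuous.
Lemma~\ref{lem:stokes} shows that $\vv$ is bounded in $W^{1,6}$. Hence $Q$ is bounded
in $L^3$, and the heat equation bounds $\thet$ in $W^{2,2}$. The second part of
Lemma~\ref{lem:stokes} then bounds $\vv$ in $W^{2,2}$. Together with \eqref{low}, this
contradicts the maximality of $T^*$, by Lemma~\ref{lem:local}.
Theorem~\ref{thm:reg} is proved. \qed

\section{Stability of the steady state -- the proof of Theorem~\ref{thm:stab}}
\label{sec:stab}

Let $\Phi=0$ and $\vf=\mathbf0$. The solution is bounded near $t=0$, so it is enough to
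consider $t\ge1$. As observed after \eqref{energy}, the constant in \eqref{final} now
grows at most polynomially in $T_0$. Thus, for some $n_0$,
\begin{equation}\label{growth}
\nm{\vv(t)}_{C^{1/6}}+\nm{\thet(t)}_{C^{1/6}}\le Ct^{n_0}\qquad(t\ge1).
\end{equation}
In this section $C$ is independent of time, and $c_1,c_2,c_3>0$ depend only on
$\Omega$, $\kappa$ and $\nu(\min\thet_0)$.

Since $\thet\ge\min\thet_0$, the kinetic energy equality
$\frac12\ddt\nm\vv_2^2+\nm Q_1=0$ and the inequalities of Korn and Poincar\'e give
\[
\nm{\vv(t)}_2^2+\int_t^\infty\nm Q_1\le Ce^{-c_1t}.
\]
The difference $\thet-\thetah$ vanishes on $\partial\Omega$ and solves
\[
(P+\vv\cdot\nabla)(\thet-\thetah)=Q-\vv\cdot\nabla\thetah .
\]
Testing with $\thet-\thetah$ and using \eqref{growth}, we find
\[
\ddt\nm{\thet-\thetah}_2^2+c_2\nm{\thet-\thetah}_2^2\le Ct^{n_0}\nm Q_1+C\nm\vv_2^2 .
\]
It follows that $\nm{\vv(t)}_2+\nm{\thet(t)-\thetah}_2\le Ce^{-c_3t}$. The
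interpolation inequality $\nm g_\infty\le C\nm g_2^{1/10}\nm g_{C^{1/6}}^{9/10}$ and
\eqref{growth} prove the theorem with $\mu=c_3/20$. \qed

\appendix
\section{Auxiliary tools}

\begin{lemma}\label{lem:stokes}
Let $a\in C(\ol\Omega)$ be positive and $\mathbf h\in L^2(\Omega)$. Let $(\vv,p)$ be the
weak solution of
\[
-\diver(a\D\vv)+\nabla p=\mathbf h,\qquad \diver\vv=0,\qquad
\vv|_{\partial\Omega}=\mathbf0,\qquad \int p=0 .
\]
Then $\nm\vv_{1,6}+\nm p_6\le C\nm{\mathbf h}_2$, where $C$ depends only on $\Omega$,
the bounds of $a$ and its modulus of continuity. If also $a\in W^{1,3}(\Omega)$, then
$\nm\vv_{2,2}\le C(1+\nm{\nabla a}_3)\nm{\mathbf h}_2$.
\end{lemma}

\begin{proof}
As $L^2\subset W^{-1,6}$, the first assertion is the classical $W^{1,q}$ estimate for a
continuous coefficient. It is obtained by freezing the coefficient in Cattabriga's
estimate for the Stokes system, see \cite[Section~IV.6]{Ga}. For the second assertion,
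write
\[
-\tfrac12\Delta\vv+\nabla(p/a)=a^{-1}\big(\mathbf h+(\D\vv)\nabla a-(p/a)\nabla a\big).
\]
The right side belongs to $L^2$, and the $W^{2,2}$ estimate for the Stokes system
applies.
\end{proof}

\begin{lemma}\label{lem:local}
Under the assumptions of Theorem~\ref{thm:reg} there is a unique maximal strong
solution on an interval $[0,T^*)$. It is smooth on $(0,T^*)\times\ol\Omega$. If it
remains bounded in $W^{2,2}$ and $\thet$ remains bounded away from zero as $t\to T^*$,
then $T^*=\infty$.
\end{lemma}

\begin{proof}
We use the following results from \cite[Chapter~5]{PS}. Consider $x'+A(x)x=F(x)$,
where $(A,F)$ is a smooth map from an open subset $\mathcal V$ of
$(\cX_0,\cX_1)_{1-1/q,q}$ into $\mathcal L(\cX_1,\cX_0)\times\cX_0$. Suppose that every
$A(x)$ has maximal $L^q$ regularity. Then each datum in $\mathcal V$ generates a unique
maximal solution in the class $W^{1,q}(\cX_0)\cap L^q(\cX_1)$. The solution is $C^\infty$
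in $t>0$ with values in $\cX_1$, and the existence time is uniform on compact subsets
of $\mathcal V$.

Take $q=10$. The interpolation space embeds into $B^{9/5}_{2,10}\subset W^{1,4}$. Let
$x=(\vv,\thet-\thetah)$ and $\mathcal V=\{\thet>0\text{ on }\ol\Omega\}$, and put
\[
A(x)=\big(-\mathbb P\diver(\nu(\thet)\D\,\cdot),\,-\kappa\Delta\big),
\]
where $\mathbb P$ is the Helmholtz projection. The remaining terms are smooth maps from
$W^{1,4}\cap\{\thet>0\}$ into $L^2$. The dependence of $\vf$ on time is handled by
adding $t$ as an unknown. By Lemma~\ref{lem:stokes}, $A(x)$ is positive and
self-adjoint on the Hilbert space $\cX_0$ with domain $\cX_1$. It therefore has maximal
$L^q$ regularity.

Bounded subsets of $\cX_1$ on which $\thet\ge c$ are relatively compact in
$\mathcal V$. This gives the continuation criterion. Smoothness in space follows from
smoothness in time by the usual elliptic bootstrap for the Stokes and Laplace
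operators.
\end{proof}

\begin{lemma}\label{lem:emb}
There are smooth solenoidal fields $X_1,\dots,X_6$ on $\ol\Omega$, tangent to
$\partial\Omega$, such that for all smooth $g$ and all $\eps\in(0,1/2)$
\begin{align*}
\nm g_{C^{1/6}}&\le C\Big(\nm g_{1,2}+\sum\nm{X_ig}_{1,2}\Big),\\
\nm g_\infty&\le C_\eps\nm g_{C^{1/6}}^\eps
\Big(\nm g_{1,2}^2+\sum\nm{(X_ig)^2}_{1,1}\Big)^{(1-\eps)/2}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\varrho\in C^\infty(\ol\Omega)$ coincide with the distance to $\partial\Omega$ in
a collar of the boundary. Let $\chi\in C_0^\infty(\Omega)$ be equal to one outside a
thinner collar. For $i=1,2,3$ put
\[
X_i=\nabla\varrho\times\mathbf e_i,\qquad
X_{3+i}=\tfrac12\operatorname{curl}(\chi\,\mathbf e_i\times x).
\]
In the collar the first three fields span the tangent planes of the level sets of
$\varrho$. Where $\chi=1$ the last three are the coordinate fields. Hence $\ol\Omega$
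is covered by finitely many smooth charts $(y,s)\in[0,1]^2\times[0,1]$ in which
$|\nabla_yg|\le C\sum|X_ig|$. On the slices $\{s=\text{const}\}$ we have the trace
embeddings $W^{1,2}\to L^4$ and $W^{1,1}\to L^1$, uniformly in $s$.

The first embedding bounds $g(\cdot,s)$ in $W^{1,4}\subset C^{1/2}$ on each slice, by
the right side of the first inequality. Also
$\nm{g(\cdot,s)-g(\cdot,s')}_{L^2}\le C|s-s'|^{1/2}\nm g_{1,2}$. The planar inequality
$\nm h_\infty\le C\nm h_2^{1/3}\nm h_{C^{1/2}}^{2/3}$ then gives H\"older continuity in
$s$ with exponent $1/6$. This proves the first assertion.

The second embedding bounds $\nm{g(\cdot,s)}_{W^{1,2}}^2$ by the bracket in the second
inequality. In the plane $W^{1,2}\subset L^q$ for all finite $q$, and
$\nm h_\infty\le C\nm h_q^{1-\eps}\nm h_{C^{1/6}}^\eps$ for $q=12(1-\eps)/\eps$. This
proves the second assertion.
\end{proof}

\end{document}
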